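\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,algorithm,enumitem}
\usepackage[round]{natbib}
\usepackage[a4paper,margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\bW}{\mathbf{W}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The Price of Acceleration without Strong Convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the running time needed to improve on the slow rate of gradient procedures in $\R^d$ when strong convexity is weak or absent. We prove two lower bounds under the Online Matrix--Vector conjecture. First, every deterministic procedure for online exp-concave optimization satisfies $\text{regret}\times\text{time per round}\geq d^{3-o(1)}$ on long horizons, already for the square loss. This trade-off is tight, and it shows that optimal regret requires the quadratic cost of the Online Newton Step. Second, every algorithm, possibly randomized, that finds a point of a convex set from a separation oracle needs time $d^{3-o(1)}$, however many oracle calls it makes. At polynomial accuracy this establishes, conditionally and up to a factor $d^{o(1)}$, the conjecture of Jiang, Lee, Song and Wong on the optimality of cutting-plane methods. Both bounds come from one reduction, which forces the procedure to follow a random walk in a hidden subspace.
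\end{abstract}

\section{Introduction}

Gradient procedures owe much of their popularity to their cost of $\cO(d)$ operations per step. On general convex losses they converge at the slow rate $1/\sqrt T$, see \citet{KW97} and \citet{Z03}. When the losses are $\alpha$-strongly convex, a regret of order $\log(T)/\alpha$ is available at the same cost \citep{HAK07}. In the i.i.d.\ setting, \citet{GW17} accelerated exponential weights by a deterministic linear-time procedure, SAEW, whose risk is of order $d_0\log(d)/(\alpha T)$ for a $d_0$-sparse optimum.

For the square loss, the factor $1/\alpha$ is not a statistical necessity. The Online Newton Step (ONS) of \citet{HAK07} has regret $\cO(d\log T)$ on all exp-concave losses, and the exponential weights of \citet{G13} replace $d$ by $d_0$ up to logarithms. These procedures are more expensive. \citet{MG23} and \citet{WZZ25} reduced the cost of the projections in ONS, but about $d^2$ operations per round remain. Sketching lowers this cost at the price of a regret term that depends on the spectrum of the gradients \citep{L16}. It is thus natural to ask whether linear cost and optimal regret are compatible without strong convexity.

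The same quadratic cost appears in high-accuracy optimization. Building on \citet{V89} and \citet{LSW15}, \citet{JLSW20} find a point of a convex set with $\cO(d\log\kappa)$ calls to a separation oracle and $\cO(d^3\log\kappa)$ operations, where $\kappa$ is $d$ times the ratio of the outer and inner radii. They conjectured that this running time is optimal. Their evidence was the hardness, under the Online Matrix--Vector (OMv) conjecture of \citet{HKNS15}, of matrix maintenance tasks similar to those that known methods perform. This leaves open the possibility of a method that maintains no matrix.

Existing lower bounds answer neither question. The bound of \citet{ZWJ14} on the factor $1/\alpha$ concerns estimators that are required to be sparse, and that of \citet{ABH26} concerns switching comparators. \citet{MSSV22} and \citet{B24} trade oracle calls against memory, and say nothing about time once quadratic memory is allowed. The closest work is that of \citet{JPW23}. They show under OMv that maintaining a least squares solution costs $d^{2-o(1)}$ per update, provided that rows can be deleted or that the accuracy is polynomially small. However, neither a regret bound nor a solution of the feasibility problem prescribes the output at any given step.

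This paper answers both questions under OMv. We show that a successful procedure can be made to multiply an arbitrary matrix $W$ by vectors that arrive online. The optimum is placed at the end of a random walk in the graph $\{(a,Wa)\}$, and the steps of the walk are the vectors to be multiplied. A step is revealed only when the procedure has caught up with the previous one. Each displacement of the procedure then gives an accurate product of $W$ with a rough approximation of the step, and the remainder is treated in the same way. Hiding a subspace behind the oracle goes back to \citet{MSSV22}, and amplifying a rough solver to contradict OMv goes back to \citet{JPW23}. The new ingredients are the random walk, which makes catching up unavoidable, and a filter that keeps its steps from accumulating in a few directions.

Section~\ref{sec:prel} describes the setting and Section~\ref{sec:red} the reduction. We apply it to square linear regression in Section~\ref{sec:square} and to cutting-plane methods in Section~\ref{sec:cut}. The proofs are in the appendix.

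\section{Preliminaries}\label{sec:prel}

We write $\|\cdot\|$ for the Euclidean and operator norms, and $\tO$ hides polylogarithmic factors. Running times are counted on a word RAM with logarithmic word size and access to random bits. The numbers given to a procedure are dyadic rationals with $\cO(\log d)$ bits. Its outputs are written in binary, and writing a point of $\R^d$ costs at least $d$. Our assumption is the conjecture of \citet{HKNS15}.

\begin{quote}
\textbf{(OMv)} An algorithm receives $M\in\{0,1\}^{N\times N}$ and then $v_1,\dots,v_N\in\{0,1\}^N$, and must output the Boolean product $Mv_i$ before it sees $v_{i+1}$. For no $\epsilon>0$ can this be done in time $\cO(N^{3-\epsilon})$ with error probability at most $1/3$.
\end{quote}

Our theorems are unconditional reductions to the following task. Throughout, $n$ is a sufficiently large power of two. A \emph{multiplier with saving} $\epsilon\in(0,1]$ preprocesses $M\in\{0,1\}^{n\times n}$ in polynomial time. It then receives any fixed sequence of $m$ vectors of $\{0,1\}^n$ online, for some $n\leq m\leq n^{\cO(1)}$. With probability at least $2/3$ it outputs all their exact integer products with $M$, in time $\tO(mn^{2-\epsilon})$. Such a multiplier contradicts (OMv), by Lemma~\ref{lem:omv} in Appendix~\ref{app:omv}.

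\paragraph{Online optimization setting}
A procedure repeatedly submits a point of $\R^d$ and receives a vector in return. We consider two goals.
\begin{itemize}
\item \emph{Regret.} At time $t$ the procedure outputs $\theta_t$ with $\|\theta_t\|\leq1$. Having seen $\theta_1,\dots,\theta_t$, the environment chooses a convex loss $\ell_t$. The regret is
\[
\Reg_T:=\sum_{t=1}^T\ell_t(\theta_t)-\min_{\|\theta\|_1\leq1}\sum_{t=1}^T\ell_t(\theta).
\]
For a deterministic procedure, a bound against all such environments is the same as a bound on all fixed sequences of losses. We take the comparator in the smaller ball so that the lower bound covers both the Euclidean and the $\ell_1$ geometry.
\item \emph{Feasibility.} An unknown convex set $K\subset[-1,1]^d$ contains a ball of a given radius. On a query $\theta$, a separation oracle either states that $\theta\in K$ or returns a vector $g$ with $g^\top(\theta-\theta')>0$ for all $\theta'\in K$. It may choose among the valid answers according to the past queries. The goal is to output a point of $K$.
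\end{itemize}

Our main results are Theorems~\ref{thm:regret} and~\ref{thm:cut}. Under (OMv) they give, for these two goals respectively,
\[
\text{regret}\times\text{amortized time per round}\geq d^{3-o(1)}
\qquad\text{and}\qquad
\text{total time}\geq d^{3-o(1)}.
\]
The upper bounds quoted in the introduction count arithmetic operations. Our lower bounds apply to that count for every method that works with $d^{o(1)}$-bit numbers. The precision must be limited in some way: with unit-cost arithmetic on unbounded numbers, a column of $M$ can be packed into one number and (OMv) itself fails.

\section{Reduction from online matrix--vector products}\label{sec:red}

Let $W:=M/n$, so that $\|W\|\leq1$. We first show that a weak subroutine suffices to compute exact products. We then explain how to obtain this subroutine from an optimization procedure.

\subsection{Rough products on spread sequences}

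A sequence $r_1,\dots,r_m\in n^{-3}\mathbb{Z}^n$ is \emph{$\Gamma$-spread} if $\|r_s\|\leq1$ for all $s$ and $\sum_sr_sr_s^\top\preceq\Gamma I$. An \emph{$(m,\Gamma)$-tracker} is a randomized subroutine that preprocesses $W$ in polynomial time and then receives $r_1,\dots,r_m$ online. It answers each $r_s$ with two vectors $p_s,q_s$ whose entries have $\cO(\log n)$ bits. For every fixed $\Gamma$-spread sequence, with probability at least $1-1/\log^2n$, it must produce all $m$ answers and satisfy
\begin{equation}\label{eq:track}
\|p_s-r_s\|\leq\tfrac15\qquad\text{and}\qquad\|q_s-Wp_s\|\leq n^{-2},\qquad 1\leq s\leq m.
\end{equation}
Its running time does not include the preprocessing.

Algorithm~\ref{alg:refine} chains logarithmically many trackers, each working on the remainder left by the previous one. These remainders have no reason to be spread. Each level therefore multiplies a random fraction $1/\Lambda$ of its vectors by brute force, and uses them to filter the later ones. The sampling is in the spirit of online row sampling \citep{CMP16}. We write $[u]$ for the coordinatewise rounding of $u$ toward zero on the grid $n^{-3}\mathbb{Z}^n$.

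\begin{algorithm}[ht]
\caption{Refinement}\label{alg:refine}
\textbf{Parameters:} a power of two $\Lambda\in[1,n]$, a power of two $\nu\in[2\sqrt n,4\sqrt n]$, and $L=2\log_2n$.\\
\textbf{Initialization:} each level $j=1,\dots,L$ has an independent tracker and a list of triples $(w_i,r_i,Wr_i)$. The lists are initially empty and are emptied after every $n$ queries.\\[3pt]
On a query $v\in\{0,1\}^n$, set $w^{(1)}:=v/\nu$. For $j=1,\dots,L$, with $w=w^{(j)}$ and sums over the list of level $j$:
\begin{itemize}[nosep]
\item compute $u:=w-\sum_i(w_i^\top w)\,r_i$ and $r:=[u]$;
\item send $r$ to the tracker and receive $(p,q)$;
\item set $z^{(j)}:=q+\sum_i(w_i^\top w)\,Wr_i$ and $w^{(j+1)}:=[2(u-p)]$; if the tracker gives no answer or $\|p-r\|>1/5$, set both to zero instead;
\item with probability $1/\Lambda$, compute $Wr$ directly and append $(w,r,Wr)$ to the list.
\end{itemize}
Output the integer vector nearest to $n\nu\sum_{j=1}^L2^{1-j}z^{(j)}$.
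\end{algorithm}

\begin{theorem}\label{thm:refine}
Let $m\leq n^{\cO(1)}$ be a positive multiple of $n$ and let
\begin{equation}\label{eq:Gamma}
\Gamma:=8\Lambda\,\frac mn\,\log n .
\end{equation}
Given an $(m,\Gamma)$-tracker with running time $\mathsf T$, Algorithm~\ref{alg:refine} answers any fixed $m$ queries exactly in time $\tO(\mathsf T+mn^2/\Lambda)$, with probability at least $2/3$.
\end{theorem}

The proof is in Appendix~\ref{app:refine}.

\subsection{The referee}

Let $B\geq1$ and $\lambda\leq1$ be powers of two, with $B$ and $1/\lambda$ at most polynomial in $n$. We work in dimension $d=2Bn$ and write a point as $(a,b)$, where $a=(a_1,\dots,a_B)$ and $b=(b_1,\dots,b_B)$ have blocks in $\R^n$. Let $\bW:=I_B\otimes W$. Given independent uniform sign vectors $\sigma_1,\dots,\sigma_m\in\{\pm1\}^B$, define the walk and its endpoint by
\[
\mu_s:=\lambda\sum_{i\leq s}\sigma_i\otimes r_i,\qquad\theta^\ast:=(\mu_m,\bW\mu_m).
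\]
The referee (Algorithm~\ref{alg:referee}) answers the points submitted by an optimization procedure without knowing $\theta^\ast$. It checks membership in the graph of $\bW$ with the random test of \citet{F77}.

\begin{algorithm}[ht]
\caption{Referee}\label{alg:referee}
\textbf{Parameters:} $B$, $\lambda$ and $\zeta:=\lambda/(4n^2)$.\\
\textbf{Preprocessing:} draw a polynomial supply of independent uniform $h\in\{\pm1\}^{Bn}$ and compute each $\bW^\top h$.\\
\textbf{Initialization:} $s=1$ and $(a^{(0)},b^{(0)})=0$; read $r_1$.\\[3pt]
On a point $\theta\in[-1,1]^d$, let $(a,b)$ be its truncation to the grid of mesh $\zeta/(4d)$.
\begin{enumerate}[nosep,label=(\roman*)]
\item If $\|a-\mu_s\|>\lambda\sqrt B/10$, answer $g:=(a-\mu_s,0)$.
\item Otherwise take $\lceil\log^2n\rceil$ unused vectors $h$. If one of them satisfies $|h^\top b-(\bW^\top h)^\top a|>\zeta$, answer $g:=\pm(-\bW^\top h,h)$, with the sign for which $g^\top(a,b)>\zeta$.
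\item Otherwise accept the point: set $(a^{(s)},b^{(s)}):=(a,b)$ and output
\[
p_s:=\frac1{\lambda B}\sum_{k=1}^B\sigma_{s,k}\big(a^{(s)}_k-a^{(s-1)}_k\big),\qquad
q_s:=\frac1{\lambda B}\sum_{k=1}^B\sigma_{s,k}\big(b^{(s)}_k-b^{(s-1)}_k\big).
\]
If $s=m$, the referee \emph{finishes}. If not, read $r_{s+1}$, increment $s$ and return to (i) with the same point.
\end{enumerate}
\end{algorithm}

The referee computes exactly with $\cO(\log n)$-bit numbers. It spends time $\tO(d)$ per submitted point and per acceptance. Its other properties are collected below and proved in Appendix~\ref{app:referee}.

\begin{lemma}\label{lem:referee}
Fix a $\Gamma$-spread sequence. Suppose that polynomially many points are submitted, each depending only on the previous answers and on randomness independent of the referee's.
\begin{enumerate}[nosep,label=(\alph*)]
\item With probability at least $1-1/n$, every pair $(p_s,q_s)$ that is output satisfies~\eqref{eq:track}.
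\item An answer of type (i) satisfies $g^\top(\theta-\theta^\ast)=D-Z$, where $D$ is determined by the history up to this answer and $\frac34\|g\|^2\leq D\leq\frac54\|g\|^2$. Conditionally on this history, $Z$ is a Rademacher sum with variance at most $\lambda^2\Gamma\|g\|^2$.
\item An answer of type (ii) satisfies $g^\top\theta^\ast=0$, $g^\top\theta\geq\zeta/2$ and $\|g\|\leq\sqrt d$.
\end{enumerate}
\end{lemma}

By (a), any procedure that makes the referee finish with high probability yields a tracker. Properties (b) and (c) will show that a successful procedure has to do so.

\section{Square linear regression}\label{sec:square}

We consider the losses
\begin{equation}\label{eq:loss}
\ell_t(\theta)=(y_t-x_t^\top\theta)^2+\alpha\|\theta\|^2,\qquad\|x_t\|\leq1,\quad|y_t|\leq2,
\end{equation}
where $\alpha\in[0,1]$ is known. After its output $\theta_t$, the procedure receives $x_t$ and the residual $y_t-x_t^\top\theta_t$. These determine the gradient, and in fact the whole loss. On the unit ball, the losses are Lipschitz and exp-concave with absolute constants.

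\begin{theorem}\label{thm:regret}
Let $\rho,\tau\geq1$ satisfy $\epsilon:=3-\rho-\tau>0$. Let $T=d^C$ for a fixed integer $C\geq12$, and let $0\leq\alpha\leq d^{-8}$. Suppose that, for all large $d$, a possibly randomized procedure runs in total time at most $Td^\tau$ and satisfies $\E[\Reg_T]\leq d^\rho$ against every environment that uses the losses~\eqref{eq:loss}. Then there is a multiplier with saving $\epsilon/2$. In particular, no such procedure exists under (OMv).
\end{theorem}

The proof, in Appendix~\ref{app:regret}, shows that every round costs a fixed amount of expected regret until the referee finishes.

\begin{remark}
Under (OMv), a deterministic procedure with regret $\tO(d)$ needs $d^{2-o(1)}$ time per round. This includes any deterministic procedure with the full-matrix guarantee of MetaGrad \citep{vEK16}, which implies such a regret. Since $C$ is arbitrary, allowing an additional cost $d^{\cO(1)}T^{1-c}$ with $c>0$ does not help.
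\end{remark}

\begin{remark}
At linear cost, the dependence on strong convexity must be polynomial. Taking $\alpha=d^{-8}$ rules out a regret $\tO(d\,\alpha^{-c})$ with $\tO(d)$ time per round for every $c<1/8$. Similarly, restricting the losses to $d_0$ coordinates rules out a regret $\tO(d_0)$ against $d_0$-sparse vectors with $\tO(d)$ time per round, as soon as $d_0=d^\gamma$ with $\gamma>1/2$.
\end{remark}

\begin{remark}
The environment in the proof reacts to the current point $\theta_t$. Theorem~\ref{thm:regret} thus covers all deterministic procedures on individual sequences. It does not cover randomized procedures on sequences fixed in advance, i.i.d.\ data as in \citet{GW17}, or forecasters that see $x_t$ first and output only a scalar. We have not optimized the exponents $8$ and $12$.
\end{remark}

\subsection*{Tightness of the trade-off}

On the unit ball, the variant of ONS due to \citet{WZZ25} has regret $\cO(d\log T)$ and uses $\cO(d^2T+d^3\sqrt{T\log T})$ arithmetic operations. Run it on averages of $k$ consecutive losses, for some $1\leq k\leq d$. Averaging preserves the Lipschitz and exp-concavity constants, so the regret is $\cO(kd\log T)$. For $T\geq d^{12}$ the cost is $\cO(d^2/k)$ operations per round. Every pair $\rho,\tau\geq1$ with $\rho+\tau=3$ is therefore attained up to a logarithm, and under (OMv) no deterministic sketching scheme improves polynomially on this batching in the worst case.

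\section{Cutting-plane methods}\label{sec:cut}

In the previous section the answers of the referee need only be correct on average, and one copy of the walk suffices. A separation oracle must be correct at every call. This is the purpose of the $B$ independently signed copies. They multiply the length of a step by $\sqrt B$, while the bound on the fluctuation of the walk in any fixed direction stays the same.

\begin{theorem}\label{thm:cut}
Let $\epsilon\in(0,1]$. Suppose that a randomized algorithm runs in time $\cO(d^{3-\epsilon})$ and has the following guarantee. For every convex $K\subset[-1,1]^d$ that contains a ball of radius $d^{-5}$, and every separation oracle for $K$, it outputs a point of $K$ with probability at least $2/3$. Then there is a multiplier with saving $\epsilon/4$. In particular, no such algorithm exists under (OMv).
\end{theorem}

The proof is in Appendix~\ref{app:cut}.

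\begin{remark}
The theorem places no restriction on the memory or on the number of oracle calls, and the hard sets are cubes. It matches the $\cO(d^3\log\kappa)$ operations of \citet{JLSW20} up to $d^{o(1)}$ when $\kappa=d^{C}$ with $C\geq6$. We do not obtain the factor $\log\kappa$ of their conjecture for exponentially large $\kappa$. Nor do we claim the bound for minimizing a fixed convex function with a first-order oracle, whose answers carry more information.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem[Assos et~al.(2026)]{ABH26} A.~Assos, A.~Brahmbhatt and E.~Hazan. Tracking a small set of experts in online convex optimization. arXiv:2610.20416, 2026.
\bibitem[Blanchard(2024)]{B24} M.~Blanchard. Gradient descent is Pareto-optimal in the oracle complexity and memory tradeoff for feasibility problems. \emph{FOCS}, 2024.
\bibitem[Cohen et~al.(2016)]{CMP16} M.~B. Cohen, C.~Musco and J.~Pachocki. Online row sampling. \emph{APPROX}, 2016.
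\bibitem[Freivalds(1977)]{F77} R.~Freivalds. Probabilistic machines can use less running time. \emph{IFIP Congress}, 1977.
\bibitem[Gaillard and Wintenberger(2017)]{GW17} P.~Gaillard and O.~Wintenberger. Sparse accelerated exponential weights. \emph{AISTATS}, 2017. arXiv:1610.05022.
\bibitem[Gerchinovitz(2013)]{G13} S.~Gerchinovitz. Sparsity regret bounds for individual sequences in online linear regression. \emph{JMLR}, 14, 2013.
\bibitem[Hazan et~al.(2007)]{HAK07} E.~Hazan, A.~Agarwal and S.~Kale. Logarithmic regret algorithms for online convex optimization. \emph{Machine Learning}, 69, 2007.
\bibitem[Henzinger et~al.(2015)]{HKNS15} M.~Henzinger, S.~Krinninger, D.~Nanongkai and T.~Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. \emph{STOC}, 2015.
\bibitem[Jiang et~al.(2020)]{JLSW20} H.~Jiang, Y.~T. Lee, Z.~Song and S.~C. Wong. An improved cutting plane method for convex optimization, convex-concave games and its applications. \emph{STOC}, 2020. arXiv:2004.04250.
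\bibitem[Jiang et~al.(2023)]{JPW23} S.~Jiang, B.~Peng and O.~Weinstein. The complexity of dynamic least-squares regression. \emph{FOCS}, 2023.
\bibitem[Kivinen and Warmuth(1997)]{KW97} J.~Kivinen and M.~K. Warmuth. Exponentiated gradient versus gradient descent for linear predictors. \emph{Information and Computation}, 132, 1997.
\bibitem[Lee et~al.(2015)]{LSW15} Y.~T. Lee, A.~Sidford and S.~C. Wong. A faster cutting plane method and its implications for combinatorial and convex optimization. \emph{FOCS}, 2015.
\bibitem[Luo et~al.(2016)]{L16} H.~Luo, A.~Agarwal, N.~Cesa-Bianchi and J.~Langford. Efficient second order online learning by sketching. \emph{NeurIPS}, 2016.
\bibitem[Marsden et~al.(2022)]{MSSV22} A.~Marsden, V.~Sharan, A.~Sidford and G.~Valiant. Efficient convex optimization requires superlinear memory. \emph{COLT}, 2022.
\bibitem[Mhammedi and Gatmiry(2023)]{MG23} Z.~Mhammedi and K.~Gatmiry. Quasi-Newton steps for efficient online exp-concave optimization. \emph{COLT}, 2023.
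\bibitem[Tropp(2012)]{T12} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Foundations of Computational Mathematics}, 12, 2012.
\bibitem[Vaidya(1989)]{V89} P.~M. Vaidya. A new algorithm for minimizing convex functions over convex sets. \emph{FOCS}, 1989.
\bibitem[van Erven and Koolen(2016)]{vEK16} T.~van Erven and W.~M. Koolen. MetaGrad: multiple learning rates in online learning. \emph{NeurIPS}, 2016.
\bibitem[Wang et~al.(2025)]{WZZ25} Y.-H. Wang, P.~Zhao and Z.-H. Zhou. A simple, optimal and efficient algorithm for online exp-concave optimization. arXiv:2512.23190, 2025.
\bibitem[Zhang et~al.(2014)]{ZWJ14} Y.~Zhang, M.~J. Wainwright and M.~I. Jordan. Lower bounds on the performance of polynomial-time algorithms for sparse linear regression. \emph{COLT}, 2014.
\bibitem[Zinkevich(2003)]{Z03} M.~Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. \emph{ICML}, 2003.
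\end{thebibliography}

\newpage
\appendix
\begin{center}\Large\bfseries SUPPLEMENTARY MATERIAL\end{center}

\section{Proofs}

\subsection{Lemma~\ref{lem:omv}}\label{app:omv}

The following blocking argument is essentially that of \citet{HKNS15}. We include it because our preprocessing may cost more than all the queries together.

\begin{lemma}\label{lem:omv}
If there is a multiplier with saving $\epsilon>0$, then (OMv) is false.
\end{lemma}

\begin{proof}
Let $c\geq1$ be such that $m$ and the preprocessing time are at most $n^c$. Given an $N\times N$ matrix, choose a power of two $n\in(N^{1/c}/2,N^{1/c}]$ and cut the matrix into $\cO(N^2/n^2)$ blocks of size $n\times n$, padding with zeros. Preprocess $\cO(\log N)$ independent multipliers for each block. This takes time $\tO(N^2n^{c-2})=\tO(N^3/n^2)$.

Treat the $N$ queries online in consecutive groups of $m\leq N$. After each group, undo the memory writes so as to restore the preprocessed state. For each block and query, take the majority answer of the independent copies, and add up the results. By Hoeffding's inequality and a union bound, all the integer products are correct with probability at least $2/3$, and they determine the Boolean ones. The queries cost $\tO\big((N/n)^2Nn^{2-\epsilon}\big)=\tO(N^{3-\epsilon/c})$.
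\end{proof}

\subsection{Proof of Theorem~\ref{thm:refine}}\label{app:refine}

Rounding toward zero does not increase the norm, and $\|u-[u]\|\leq n^{-5/2}$. If $\|p-r\|\leq1/5$, then $\|u-p\|\leq1/4$. Hence $\|w^{(j)}\|\leq1/2$ at every level, whether or not the trackers succeed.

\paragraph{Step 1. The sequences sent to the trackers are spread.}
Fix a level and let $A:=I-\sum_ir_iw_i^\top$, where the sum is over its current list. Then $u=Aw$. Write $u=r+e$, with $\|e\|^2\leq n^{-5}$. Appending a triple replaces $A$ with $A'=A-rw^\top$, and
\[
A'A'^\top=AA^\top-(2-\|w\|^2)\,rr^\top-er^\top-re^\top\preceq AA^\top-rr^\top+2n^{-5}I .
\]
Here we used $-er^\top-re^\top\preceq\frac12rr^\top+2ee^\top$ and $\|w\|^2\leq1/4$. A list has at most $n$ entries, so at all times
\begin{equation}\label{eq:potential}
AA^\top+\sum_ir_ir_i^\top\preceq2I .
\end{equation}
In particular $\|r\|\leq\|A\|\,\|w\|\leq1$.

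Now let $r_1,\dots,r_m$ denote all the vectors sent to the tracker of this level, and let $\xi_s$ indicate that $r_s$ is appended. Summing~\eqref{eq:potential} over the $m/n$ successive lists gives $\sum_s\xi_sr_sr_s^\top\preceq(2m/n)I$. The vector $r_s$ is determined by the lower levels and by $\xi_1,\dots,\xi_{s-1}$. Lemma~\ref{lem:martingale} therefore yields, with probability at least $1-1/n$,
\[
\sum_{s=1}^mr_sr_s^\top\preceq2\Lambda\Big(\frac{2m}n+2\log n\Big)I\preceq\Gamma I .
\]

\paragraph{Step 2. The output is exact.}
The answers of a tracker affect only the inputs of higher levels. The sequence that it receives is thus independent of its own randomness, and its guarantee applies conditionally on that sequence. So all the trackers satisfy~\eqref{eq:track}, except with probability $L(1/n+1/\log^2n)=o(1)$.

On this event, the identity $w=u+\sum_i(w_i^\top w)r_i$ gives
\[
Ww^{(j)}-z^{(j)}-\tfrac12Ww^{(j+1)}=(Wp-q)+W\big(u-p-\tfrac12w^{(j+1)}\big).
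\]
The right-hand side has norm at most $2n^{-2}$. Multiplying by $2^{1-j}$ and summing over $j$, we get
\[
\Big\|Ww^{(1)}-\sum_{j=1}^L2^{1-j}z^{(j)}\Big\|\leq4n^{-2}+2^{-L}=5n^{-2}.
\]
Since $Mv=n\nu Ww^{(1)}$ and $5n^{-2}\cdot n\nu\leq20/\sqrt n<1/2$, the final rounding returns $Mv$.

\paragraph{Step 3. Running time.}
The vectors $w$ and $r$ lie on a fixed grid, so all computations are exact with $\cO(\log n)$-bit numbers. A list has expected length at most $n/\Lambda$, and a direct product is computed with probability $1/\Lambda$. Outside the trackers, each level thus costs $\cO(n^2/\Lambda)$ per query in expectation. We stop if the total of these costs exceeds ten times the bound on its expectation. By Markov's inequality, this adds at most $1/10$ to the error probability. \qed

\subsection{Proof of Lemma~\ref{lem:referee}}\label{app:referee}

\emph{(a)} For fixed $z$ and uniform signs $h$, we have $\E(h^\top z)^2=\|z\|^2$ and $\E(h^\top z)^4\leq3\|z\|^4$. For $z\neq0$, the Paley--Zygmund inequality gives $\Prob(|h^\top z|>\|z\|/2)\geq3/16$. Unused test vectors are independent of the submitted point. A point with $\|b-\bW a\|>2\zeta$ thus passes step (ii) with probability at most $(13/16)^{\log^2n}$. By a union bound, with probability at least $1-1/n$ all the accepted points satisfy
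\[
\|a^{(s)}-\mu_s\|\leq\lambda\sqrt B/10\qquad\text{and}\qquad\|b^{(s)}-\bW a^{(s)}\|\leq2\zeta .
\]
Both bounds also hold for $s=0$. The map $a\mapsto(\lambda B)^{-1}\sum_k\sigma_{s,k}a_k$ has norm $1/(\lambda\sqrt B)$ and sends $\mu_s-\mu_{s-1}$ to $r_s$. Hence $\|p_s-r_s\|\leq1/5$. The same map sends $(b^{(s)}-\bW a^{(s)})-(b^{(s-1)}-\bW a^{(s-1)})$ to $q_s-Wp_s$. Hence $\|q_s-Wp_s\|\leq4\zeta/\lambda=n^{-2}$.

\emph{(b)} The decomposition holds with
\[
D:=\|g\|^2+g^\top\big(\theta-(a,b)\big)\qquad\text{and}\qquad Z:=(a-\mu_s)^\top(\mu_m-\mu_s).
\]
The bounds on $D$ follow from $\|\theta-(a,b)\|\leq\zeta/(4\sqrt d)\leq\lambda/40\leq\|g\|/4$. If $g_1,\dots,g_B$ are the blocks of $a-\mu_s$, then
\[
Z=\lambda\sum_{i>s}\sum_{k=1}^B\sigma_{i,k}\,g_k^\top r_i .
\]
The signs with $i>s$ have not been used yet, so they are independent and uniform given the history. As the sequence is fixed and $\Gamma$-spread, the conditional variance of $Z$ is at most $\lambda^2\Gamma\sum_k\|g_k\|^2=\lambda^2\Gamma\|g\|^2$.

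\emph{(c)} The vector $g$ is orthogonal to the graph of $\bW$, which contains $\theta^\ast$. The entries of $W$ lie in $[0,1/n]$, so $\|g\|_\infty\leq1$. It follows that $\|g\|\leq\sqrt d$ and $g^\top\theta\geq\zeta-d\cdot\zeta/(4d)\geq\zeta/2$. \qed

\subsection{Proof of Theorem~\ref{thm:regret}}\label{app:regret}

Take $B=1$, so that $d=2n$. Let $\Lambda$ be the largest power of two not exceeding $n^{\epsilon/2}$. Let $m$ be the largest multiple of $n$ for which the number $\Gamma$ in~\eqref{eq:Gamma} is at most $T/(d^\rho\log^3n)$. Since $\rho<2$ and $T\geq d^{12}$,
\begin{equation}\label{eq:range}
d^9\leq\frac{T}{2d^\rho\log^3n}\leq\Gamma\leq\frac{T}{d^\rho\log^3n}.
\end{equation}
Let $\eta$ be the power of two with $1/(1000\Gamma)<\eta\leq1/(500\Gamma)$, and set $\lambda:=16n^3\eta\leq1$. We construct an $(m,\Gamma)$-tracker. Fix a $\Gamma$-spread sequence.

\paragraph{Step 1. The environment.}
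At time $t$, submit $\theta_t$ to the referee and define $x_t$ as follows.
\begin{itemize}[nosep]
\item For an answer $g$ of type (i), let $x_t:=cg$, where $c$ is the power of two with $\eta/2<c\|g\|^2\leq\eta$. Since $\|g\|>\lambda/10$, we have $\|x_t\|\leq10\eta/\lambda\leq1$.
\item For an answer $g$ of type (ii), let $x_t:=g/d$, so that $\|x_t\|\leq1$.
\item If the referee has finished, let $x_t:=0$.
\end{itemize}
We call the round \emph{active} in the first two cases. In all cases let $y_t:=x_t^\top\theta_t-1$. Then $|y_t|\leq2$ and the residual given to the procedure is $-1$. With $\Delta_t:=x_t^\top(\theta_t-\theta^\ast)$,
\begin{equation}\label{eq:round}
\ell_t(\theta_t)-\ell_t(\theta^\ast)\geq2\Delta_t-\Delta_t^2-\alpha\|\theta^\ast\|^2 .
\end{equation}

\paragraph{Step 2. Every active round is costly.}
For an answer of type (i), Lemma~\ref{lem:referee}(b) gives $\Delta_t=cD-cZ$ with $3\eta/8\leq cD\leq5\eta/4$. Conditionally on the history, $cZ$ is centered with variance at most $\lambda^2\Gamma\|x_t\|^2\leq100\Gamma\eta^2$. The conditional expectation of $2\Delta_t-\Delta_t^2$ is therefore at least
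\[
\tfrac34\eta-2\eta^2-100\Gamma\eta^2\geq\eta/2 .
\]
For an answer of type (ii), Lemma~\ref{lem:referee}(c) gives $\Delta_t=x_t^\top\theta_t\in[\zeta/(2d),1]$. Since $\zeta/(2d)=\eta$, we get $2\Delta_t-\Delta_t^2\geq\Delta_t\geq\eta$. In inactive rounds $\Delta_t=0$. If $T_{\mathrm a}$ denotes the number of active rounds, then
\begin{equation}\label{eq:active}
\E\sum_{t=1}^T(2\Delta_t-\Delta_t^2)\geq\frac\eta2\,\E[T_{\mathrm a}].
\end{equation}

\paragraph{Step 3. The endpoint is an admissible comparator.}
The rows of $W$ have norm at most one. Each coordinate of $\theta^\ast$ is thus a Rademacher sum with variance at most $\lambda^2\Gamma=256n^6\eta^2\Gamma\leq d^6\eta$. Consequently $\alpha\,\E\|\theta^\ast\|^2\leq\eta/d$. Moreover, $\eta\leq d^{-9}$ by~\eqref{eq:range}, so Hoeffding's inequality gives
\[
\Prob\big(\|\theta^\ast\|_1>1\big)\leq2d\exp\Big(-\frac1{2d^8\eta}\Big)\leq2de^{-d/2}.
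\]
We always have $\sum_t(\ell_t(\theta_t)-\ell_t(\theta^\ast))\leq2T$, and comparing with $\theta=0$ shows that $\Reg_T\geq-4T$. Combining these facts with~\eqref{eq:round} and~\eqref{eq:active},
\[
d^\rho\geq\E[\Reg_T]\geq\frac\eta2\,\E[T_{\mathrm a}]-\frac{\eta T}d-12\,Tde^{-d/2}.
\]

\paragraph{Step 4. Conclusion.}
For large $d$ we have $12\,Tde^{-d/2}\leq d^\rho$. Using $1/\eta<1000\Gamma$ and~\eqref{eq:range},
\[
\E[T_{\mathrm a}]\leq4000\,\Gamma d^\rho+\frac{2T}d\leq T\Big(\frac{4000}{\log^3n}+\frac2d\Big).
\]
If the referee does not finish, then $T_{\mathrm a}=T$. By Markov's inequality this has probability $\cO(1/\log^3n)$. Together with Lemma~\ref{lem:referee}(a), this shows that the procedure and the referee form an $(m,\Gamma)$-tracker.

By~\eqref{eq:Gamma} and~\eqref{eq:range}, $T=\tO(m\Lambda n^{\rho-1})$. The running time of the tracker is thus
\[
\tO(Td^\tau+md)=\tO(m\Lambda n^{\rho+\tau-1})=\tO(mn^{2-\epsilon/2}).
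\]
Since also $mn^2/\Lambda=\cO(mn^{2-\epsilon/2})$, Theorem~\ref{thm:refine} yields a multiplier with saving $\epsilon/2$. \qed

\subsection{Proof of Theorem~\ref{thm:cut}}\label{app:cut}

Take $m=n$ and $\lambda=1/(2n)$. Let $\Lambda$ be the largest power of two not exceeding $n^{\epsilon/4}$, so that $\Gamma=8\Lambda\log n$. Let $B$ be the smallest power of two with $B\geq\Gamma\log^2n$. Then $d=2Bn=\tO(n\Lambda)$. Fix a $\Gamma$-spread sequence and define
\[
K:=\theta^\ast+[-d^{-5},d^{-5}]^d .
\]
This cube contains a ball of radius $d^{-5}$. It lies in $[-1,1]^d$ because $\|\theta^\ast\|_\infty\leq\lambda m=1/2$.

The tracker runs the feasibility algorithm $\lceil\log n\rceil$ times in succession, with independent randomness, and stops as soon as the referee finishes. The referee serves as the oracle and keeps its state between runs. The output of each run is submitted as one more query. A query outside $[-1,1]^d$ is answered directly with a signed coordinate vector.

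\paragraph{Step 1. With high probability, every answer separates the query from $K$.}
All points of $K$ are within distance $d^{-9/2}$ of $\theta^\ast$. An answer is therefore valid whenever $g^\top(\theta-\theta^\ast)>d^{-9/2}\|g\|$. For type (ii), Lemma~\ref{lem:referee}(c) gives
\[
\frac{g^\top(\theta-\theta^\ast)}{\|g\|}\geq\frac\zeta{2\sqrt d}=\frac1{16n^3\sqrt d}\geq\tfrac12d^{-7/2},
\]
which suffices. For type (i) we have $\|g\|^2>\lambda^2B/100$. By Lemma~\ref{lem:referee}(b) and Hoeffding's inequality, conditionally on the history,
\[
\Prob\big(Z>\tfrac12\|g\|^2\big)\leq\exp\Big(-\frac{\|g\|^2}{8\lambda^2\Gamma}\Big)\leq\exp\Big(-\frac{\log^2n}{800}\Big).
\]
Outside this event, $g^\top(\theta-\theta^\ast)/\|g\|\geq\|g\|/4\geq1/(80n)$, which also suffices. There are polynomially many queries, so all the answers are valid with probability at least $1-1/n$.

\paragraph{Step 2. The referee finishes.}
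For the analysis, define an ideal oracle that knows $K$. It copies the simulation until the referee either finishes or is about to give an invalid answer. From then on it reports membership correctly and separates points outside $K$ with signed coordinate vectors.

Condition on all the randomness of the referee. Then $K$ is a fixed set and the ideal oracle is a valid separation oracle for it. Against this oracle, each run outputs a point of $K$ with probability at least $2/3$, given the previous runs. Hence a point of $K$ is queried with probability at least $1-3^{-\log n}\geq1-1/n$.

No valid separating answer exists for such a query. By that time, the referee must therefore have finished or produced an invalid answer. The real and ideal executions coincide until the first of these two events. With Step~1, we conclude that the referee finishes in the real execution with probability at least $1-2/n$.

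\paragraph{Step 3. Conclusion.}
By Lemma~\ref{lem:referee}(a), we have an $(n,\Gamma)$-tracker with failure probability at most $3/n$. Each query costs the algorithm at least $d$ and the referee $\tO(d)$, and the $n$ acceptances cost $\tO(nd)$. The running time of the tracker is thus
\[
\tO(d^{3-\epsilon})=\tO(n^{3-\epsilon}\Lambda^3)=\tO(n^{3-\epsilon/4}).
\]
Since also $mn^2/\Lambda=\cO(n^{3-\epsilon/4})$, Theorem~\ref{thm:refine} yields a multiplier with saving $\epsilon/4$. \qed

\section{A martingale inequality}

We use the following consequence of Lieb's concavity theorem \citep[Corollary~3.3]{T12}. For a fixed symmetric matrix $H$ and a bounded random symmetric matrix $X$,
\begin{equation}\label{eq:lieb}
\E\tr\exp(H+X)\leq\tr\exp\big(H+\log\E e^X\big).
\end{equation}

\begin{lemma}\label{lem:martingale}
Let $(\mathcal F_s)$ be a filtration. For $1\leq s\leq m$, let $r_s\in\R^n$ be $\mathcal F_{s-1}$-measurable with $\|r_s\|\leq1$. Let $\xi_s$ be an $\mathcal F_s$-measurable Bernoulli variable with mean $1/\Lambda$, independent of $\mathcal F_{s-1}$. With probability at least $1-1/n$,
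\[
\sum_{s=1}^mr_sr_s^\top\preceq2\Lambda\Big(\sum_{s=1}^m\xi_sr_sr_s^\top+2\log(n)\,I\Big).
\]
\end{lemma}

\begin{proof}
Let $X_s:=\big(\frac1{2\Lambda}-\xi_s\big)r_sr_s^\top$ and $\beta:=\|r_s\|^2\leq1$. The matrix $\E[e^{X_s}\mid\mathcal F_{s-1}]$ is the identity on the orthogonal complement of $r_s$. On the direction $r_s$, its eigenvalue is
\[
e^{\beta/(2\Lambda)}\Big(1-\frac{1-e^{-\beta}}\Lambda\Big)\leq1,
\]
because $1-e^{-\beta}\geq\beta/2$. Its logarithm is thus negative semidefinite. The map $\tr\exp$ is monotone for the semidefinite order, so applying~\eqref{eq:lieb} conditionally for $s=m,\dots,1$ gives $\E\tr\exp(\sum_sX_s)\leq n$. By Markov's inequality, the largest eigenvalue of $\sum_sX_s$ is at most $2\log n$ with probability at least $1-1/n$. Rearranging gives the claim.
\end{proof}

\end{document}
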